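# The isomorphism problem for algebraic varieties is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether two smooth projective threefolds over $\overline{\mathbb Q}$ are isomorphic. This answers a question of Totaro. The same holds for normal projective surfaces, smooth quasi-projective surfaces, smooth affine varieties and finitely generated commutative rings. It also holds for $\mathbb Q$-isomorphism of smooth projective rational surfaces. The proof realizes any finitely generated subgroup of $\mathrm{SL}_2(\mathbb Q)^r$ as the tangent action of the full automorphism group of a Looijenga pair.

## 1. Introduction

In 2007 Totaro asked whether it is undecidable if two given varieties are isomorphic [P1]. Poonen's survey [P2] poses the problem over $\overline{\mathbb Q}$ and notes that the answer is known over no field. Arapura asked the same question for commutative algebras and schemes in 2010 (see [Ya, §1]).

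**Previous results.** Over $\overline{\mathbb Q}$, algorithms are known for smooth curves and for varieties of general type (see [P2] and [Ya, §1]). Yasuda [Ya] gave algorithms for:

- one-dimensional projective schemes and reduced quasi-projective curves;
- smooth projective varieties with $K$ or $-K$ big;
- K3 surfaces with finite automorphism group.

Truong [Tr] treated maps of bounded degree. The known negative results concern other problems. Poonen [P1] showed that one cannot decide whether some automorphism maps a given point into a given subvariety. Kanel-Belov and Chilikov [KC] showed that one cannot decide whether one variety embeds in another. To our knowledge, undecidability of isomorphism itself was not known for any class of varieties, or for finitely generated commutative rings.

**New results.** For a scheme $\mathcal V$ over $\mathbb A^1_{\mathbb Q}$, write $\mathcal V_n$ for its fibre at $n\in\mathbb Z$.

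**Theorem 1.** *Let $\Sigma\subset\mathbb Z$ be a recursively enumerable set containing $0$.*

**(a)** *There is a smooth projective family $\mathcal X\to\mathbb A^1_{\mathbb Q}$ of rational surfaces such that $\mathcal X_n\cong\mathcal X_0$ over $\mathbb Q$ if and only if $n\in\Sigma$.*

**(b)** *For each class below there is a family $\mathcal V\to\mathbb A^1_{\mathbb Q}$ of varieties in that class with the following property. If $n\in\Sigma$, then $\mathcal V_n\cong\mathcal V_0$ over $\mathbb Q$. If $n\notin\Sigma$, then $\mathcal V_n$ and $\mathcal V_0$ are not isomorphic over any extension of $\mathbb Q$.*

1. *Smooth quasi-projective rational surfaces.*
2. *Smooth projective threefolds.*
3. *Normal projective rational surfaces with one singular point.*
4. *Smooth affine varieties.*

*The morphism $\mathcal V\to\mathbb A^1$ is quasi-projective in case 1, projective in cases 2 and 3, and affine of finite type in case 4.*

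**(c)** *There is a finitely generated commutative $\mathbb Z[t]$-algebra $\mathcal A$ such that the rings $\mathcal A/(t-n)$ and $\mathcal A/(t)$ are isomorphic if and only if $n\in\Sigma$.*

Take $\Sigma$ non-recursive. Equations for the $n$-th fibre are obtained by substituting $t=n$ in a fixed finite list of polynomials. This gives the following.

**Corollary 2.** *Over every field of characteristic zero, isomorphism is undecidable in each of the four classes in (b). This holds even when the varieties have rational coefficients and one of them is fixed. Isomorphism of finitely generated commutative rings is undecidable, and so is $\mathbb Q$-isomorphism of smooth projective rational surfaces.*

By the results on curves, two is the least dimension in which undecidability can occur over $\overline{\mathbb Q}$. We do not settle $\overline{\mathbb Q}$-isomorphism of surfaces that are both smooth and projective. We also do not treat positive characteristic or birational equivalence.

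A *Looijenga pair* $(Y,D)$ is a smooth projective rational surface with an anticanonical cycle of rational curves. The geometric input to Theorem 1 is the following.

**Theorem 3.** *Let $M\subset \mathrm{SL}_2(\mathbb Q)^r$ be a finitely generated subgroup. There are a negative definite Looijenga pair $(Y,D)$ over $\mathbb Q$ and points $o_1,\dots,o_r\in (Y\setminus D)(\overline{\mathbb Q})$ with the following properties.*

- *Every automorphism of $Y_{\overline{\mathbb Q}}$ is defined over $\mathbb Q$, fixes $D$ pointwise and fixes each $o_k$.*
- *In suitable bases, the image of $\operatorname{Aut}(Y_{\overline{\mathbb Q}})$ in $\prod_k \mathrm{GL}(T_{o_k}Y)$ is exactly $M$.*

**Method and credit.** We start from an idea of Li and Torres [LT]. They choose a Looijenga pair with torsion period point, which has many automorphisms. They then blow up a point with a large stabilizer and obtain a non-arithmetic automorphism group.

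We make the period point torsion on exactly one prescribed sublattice, the Galois-invariant one. This lets us compute the whole automorphism group by the classical Noether–Fano method, in the form used by Manin and Iskovskikh over non-closed fields. We then blow up fixed points and tangent directions. Isomorphism of the resulting surfaces becomes membership in $M$, which is undecidable for Mihailova's subgroups [Mi].

Using blow-ups to cut out stabilizers also underlies the examples of Lesieutre [Le], Dinh–Oguiso [DO] and Dinh–Oguiso–Yu–Zhou [DOYZ]. Large groups fixing an anticanonical curve pointwise appear in Blanc's work [Bl]. Our passage to affine varieties combines Jouanolou's torsor [Jo], Danielewski's fibre product trick and the cancellation argument of Iitaka–Fujita [IF].

**Conventions.** Points, curves and Picard groups are taken over $\overline{\mathbb Q}$. "Galois" refers to $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$.

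If two $\mathbb Q$-varieties are isomorphic over some field, they are isomorphic over a finitely generated $\mathbb Q$-subalgebra of that field, and hence over $\overline{\mathbb Q}$. So in (b) it suffices to prove non-isomorphism over $\overline{\mathbb Q}$.

## 2. Choice of polynomials

Fix generators $(M_{j1},\dots,M_{jr})$, $1\le j\le m$, of $M$, with $m,r\ge1$. Put
$$e_+(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad e_-(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix}.$$
Choose $c_k\in\mathbb Q$ so that every $M_{jk}e_-(-c_k)$ has nonzero lower left entry. Any such matrix in $\mathrm{SL}_2(\mathbb Q)$ has the form $e_+(u)e_-(l)e_+(u')$. So there are rational numbers $u_{jk},l_{jk},u'_{jk}$ with
$$M_{jk}=e_+(u_{jk})\,e_-(l_{jk})\,e_+(u'_{jk})\,e_-(c_k).\tag{1}$$

Put $\xi_k=3^k\sqrt2$ and $\eta_k=3^k\sqrt3$. For a rational function $f(z)$, write $\theta f=zf'/f$. We seek polynomials $P_0,P_1,Q_0,\dots,Q_m\in\mathbb Q[z]$ satisfying the following conditions for all $k$.

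- **(P)** At the points $\pm2^j\xi_k$, $0\le j\le m$, we have $P_0=1$, $\theta P_0=0$ and $P_1=2$. Moreover $\theta P_1(\pm\xi_k)=c_k$, and $\theta P_1(\pm2^j\xi_k)=-l_{jk}$ for $j\ge1$.
- **(Q)** At the points $\pm\eta_k$ and $\pm2\eta_k$, we have $\theta Q_0=0$ and $Q_j=2^j$ for $0\le j\le m$. Moreover $\theta Q_j(\pm\eta_k)=-u_{jk}$ and $\theta Q_j(\pm2\eta_k)=u'_{jk}$ for $j\ge1$.

**Lemma 4.** *There are a prime $N\ge5$ and distinct monic irreducible polynomials $P_i,Q_j$ of degree $N$, with constant term $1$, that satisfy (P), (Q) and the two conditions below. Here $\mathcal P$ is the set of roots of $P_0P_1$, and $\mathcal Q$ is the set of roots of $Q_0\cdots Q_m$.*

*(i) If $m_a\in\mathbb Z$ and $\prod_{a\in\mathcal P\cup\mathcal Q}a^{m_a}$ is a root of unity, then $m_a$ is constant on the roots of each of the $m+3$ polynomials.*

*(ii) If a map $z\mapsto\lambda z^{\pm1}$ sends one of the sets $\mathcal P,\mathcal Q$ onto one of these sets, then it is the identity.*

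*Proof.* Index the $m+3$ interpolation problems by $\alpha$. Let $R_\alpha=\prod(z-s)^2\in\mathbb Q[z]$, where $s$ runs over the nodes of problem $\alpha$. Choose a prime $N\ge\max_\alpha\deg R_\alpha+3$.

The interpolation data are Galois-equivariant. So Hermite interpolation gives a monic solution $f^*_\alpha\in\mathbb Q[z]$ of degree $N$ with $f_\alpha^*(0)=1$. It is coprime to $zR_\alpha$.

Choose distinct primes $p_\alpha$ at which all the $f^*_\beta$ and $R_\beta$ are integral and all the $R_\beta(0)$ are units. Put
$$f_\alpha=f^*_\alpha+(p_\alpha^{-1}+s_\alpha)\,zR_\alpha .$$
As a polynomial in $s_\alpha$ and $z$ this is irreducible, since it is linear in $s_\alpha$ with coprime coefficients. By Hilbert's irreducibility theorem we can choose $s_\alpha\in\mathbb Z$ so that $f_\alpha\in\mathbb Q[z]$ is irreducible. It is still a monic solution with constant term $1$.

Extend the $p_\alpha$-adic valuation to a valuation $v_\alpha$ of $\overline{\mathbb Q}$, and put $n=\deg R_\alpha+1$. The Newton polygon of $f_\alpha$ has vertices $(0,0),(1,-1),(n,-1),(N,0)$. So the roots of $f_\alpha$ consist of:

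- one root $a_\alpha$ of valuation $1$;
- $n-1$ roots of valuation $0$;
- a set $S_\alpha$ of $N-n\ge2$ roots, each of valuation $-1/|S_\alpha|$.

For $\beta\ne\alpha$, all roots of $f_\beta$ are $v_\alpha$-units. In particular the polynomials are distinct.

(i) Apply $v_\alpha\circ\sigma^{-1}$ to the relation, where $\sigma$ is any Galois automorphism. This gives
$$m_{\sigma a_\alpha}=\frac1{|S_\alpha|}\sum_{a\in S_\alpha}m_{\sigma a}.\tag{2}$$
Since $N$ is prime, the Galois group of $f_\alpha$ contains an $N$-cycle. A suitable power $\tau$ of it is an $N$-cycle with $\tau a_\alpha\in S_\alpha$. Suppose the maximum of $m_a$ over the roots of $f_\alpha$ is attained at $\tau^h a_\alpha$. By (2) with $\sigma=\tau^h$, it is also attained at $\tau^{h+1}a_\alpha$. Hence $m_a$ is constant on these roots.

(ii) The product of the elements of $\mathcal P$, or of $\mathcal Q$, is $\pm1$. So $\lambda$ is a root of unity. Take some $a_\alpha$ in the source set. Its image has $v_\alpha$-valuation $\pm1$, with the sign of the exponent. The only element of $\mathcal P\cup\mathcal Q$ with valuation $\pm1$ is $a_\alpha$. So the exponent is $+1$ and $\lambda=1$. ∎

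## 3. The surfaces and their automorphisms

Let $(x,y)$ be coordinates on $\mathbb P^1\times\mathbb P^1$. The *square* is the union of the four *sides* $x=0$, $x=\infty$, $y=0$, $y=\infty$. For $i\in\{0,1\}$ and $0\le j\le m$, let $Z_{ij}$ consist of the following points:

- $(a,0)$, where $P_i(a)=0$;
- $(a,\infty)$, where $P_{i'}(a)=0$ for some $i'\neq i$;
- $(0,a)$, where $Q_j(a)=0$;
- $(\infty,a)$, where $Q_{j'}(a)=0$ for some $j'\ne j$.

Let $Y_{ij}$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ in $Z_{ij}$. It is defined over $\mathbb Q$. The strict transform $D=D_1+\dots+D_4$ of the square, numbered cyclically, is anticanonical. Each $D_h^2\le-N$, so $D$ is negative definite.

We write $E_a$ for the exceptional curve belonging to $a\in\mathcal P\cup\mathcal Q$. We write $F_x$ and $F_y$ for the classes of the fibres $x=\text{const}$ and $y=\text{const}$.

**Lemma 5.** *For $i'\ne i$ and $j'\ne j$, the maps*
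$$(x,y)\mapsto\Big(x,\;y\frac{P_{i'}(x)}{P_i(x)}\Big),\qquad (x,y)\mapsto\Big(x\frac{Q_{j'}(y)}{Q_j(y)},\;y\Big)$$
*induce $\mathbb Q$-isomorphisms $Y_{ij}\to Y_{i'j}$ and $Y_{ij}\to Y_{ij'}$. Both are the identity on $D$, identified with the square. Under the first, $E_a$ pulls back to $F_x-E_a$ for each root $a$ of $P_iP_{i'}$. The symmetric statement holds for the second.*

*Proof.* Consider the first map. Near a root $a$ of $P_i$, it multiplies $y$ by a unit times $(x-a)^{-1}$. This is the elementary transformation that blows up $(a,0)$ and contracts the old fibre to $(a,\infty)$. Near a root of $P_{i'}$ the same holds with $0$ and $\infty$ exchanged.

Over all other $x\in\mathbb P^1$ the map is biregular. It is the identity on the fibres $x=0$ and $x=\infty$, because $P_{i'}/P_i$ equals $1$ there. So it lifts to the blow-ups of the points on these two fibres. It is also the identity at general points of $y=0$ and $y=\infty$. The second map is treated in the same way. ∎

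Call these isomorphisms *moves*. Put $Y=Y_{00}$. A *transport* is a composition of moves $T:Y\to Y_{ij}$. Define
$$A(x,y)=\Big(x,\;y\frac{P_1(x)}{P_0(x)}\Big),\qquad B_j(x,y)=\Big(x\frac{Q_j(y)}{Q_0(y)},\;y\Big),\qquad h_j=B_j^{-1}A^{-1}B_jA .$$
For $j\geq 1$, the map $h_j$ is the transport $Y_{00}\to Y_{10}\to Y_{1j}\to Y_{0j}\to Y_{00}$. Also $h_0$ is the identity. Let
$$G=\langle h_1,\dots,h_m\rangle\subset\operatorname{Aut}(Y).$$

Let $O_k$ be the set of four points $(\pm\xi_k,\pm\eta_k)$, with independent signs. It is a single Galois orbit. Put $O=\bigcup_k O_k$. At points of the torus we always use the tangent basis $x\partial_x,\ y\partial_y$.

**Lemma 6.** *(i) The group $G$ fixes $O$ pointwise. The differential of $g\in G$ has the same matrix $\rho_k(g)$ at all four points of $O_k$. The image of $\rho=(\rho_1,\dots,\rho_r)$ is $M$.*

*(ii) Every transport $T:Y\to Y_{ij}$ equals $B_jA^ig$ for some $g\in G$. In particular $T(O_k)=\{(\pm2^j\xi_k,\pm2^i\eta_k)\}$, and every transport $Y\to Y$ lies in $G$.*

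*Proof.* (i) Let $(\xi,\eta)\in O_k$. By (P) and (Q), the four factors of $h_j$ act by
$$(\xi,\eta)\mapsto(\xi,2\eta)\mapsto(2^j\xi,2\eta)\mapsto(2^j\xi,\eta)\mapsto(\xi,\eta).$$
In our bases, $dA=e_-(\theta P_1-\theta P_0)$ and $dB_j=e_+(\theta Q_j-\theta Q_0)$. So the four successive differentials are $e_-(c_k)$, $e_+(u'_{jk})$, $e_-(l_{jk})$ and $e_+(u_{jk})$. By (1), $\rho_k(h_j)=M_{jk}$.

(ii) Use induction on the number of moves. A move $B_{j'}B_j^{-1}$ turns $B_jA^ig$ into $B_{j'}A^ig$. For the moves $A^{\pm1}$, use the identities $A\,B_j=B_jA\,h_j^{-1}$ and $A^{-1}B_jA=B_jh_j$. ∎

## 4. Torsion periods detect Galois invariance

Let $\Lambda\subset\operatorname{Pic}Y$ be the orthogonal complement of $D_1,\dots,D_4$. The group $\operatorname{Pic}^0(D)$ of line bundles of multidegree zero is isomorphic to $\overline{\mathbb Q}^{\,*}$. Write $[a]_h$ for the point of $D_h$ with coordinate $a\ne0,\infty$. Then $[a]_h-[1]_h$ corresponds to $a^{\pm1}$, where the sign depends only on $h$ ([GHK, Lemma 2.1], [Fr, Lemma 1.6]). The restriction map $\Lambda\to\operatorname{Pic}^0(D)$ is the *period point*.

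**Lemma 7.** *A class $L\in\Lambda$ is Galois-invariant if and only if $L|_D$ is torsion. Every automorphism of $Y_{\overline{\mathbb Q}}$ preserves the group of Galois-invariant classes in $\operatorname{Pic}Y$.*

*Proof.* Let $\mu_\infty$ be the group of roots of unity. Define a homomorphism $\chi:\operatorname{Pic}Y\to\overline{\mathbb Q}^{\,*}/\mu_\infty$ by
$$\chi(L)=L|_D\otimes\mathcal O_D\Big(-\sum_h(L\cdot D_h)[1]_h\Big)\pmod{\mu_\infty}.$$
Then $\chi(F_x)=\chi(F_y)=1$ and $\chi(E_a)=a^{\pm1}$. The sign is constant on the roots of each polynomial, because the corresponding points lie on one side.

The roots of each polynomial have product $-1$. Together with Lemma 4(i), this shows that $\ker\chi$ consists of the classes whose coefficient of $E_a$ is constant on the roots of each polynomial. The polynomials are irreducible, so these are exactly the Galois-invariant classes. This proves the first claim.

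Since $D$ is negative definite, it is the only member of $|-K_Y|$. So every automorphism permutes the $D_h$. It therefore preserves $\Lambda_0=\{L\in\Lambda: L|_D\text{ is torsion}\}$. We have
$$\operatorname{Pic}(Y)_{\mathbb Q}=\Lambda_{\mathbb Q}\oplus\bigoplus_h\mathbb QD_h ,$$
and the Galois-invariant subspace is $(\Lambda_0)_{\mathbb Q}\oplus\bigoplus_h\mathbb QD_h$. Every automorphism preserves this subspace. ∎

## 5. Determination of all isomorphisms

Let $\Theta=\{[1:0],[0:1],[1:1]\}\subset\mathbb P^1$. For $b=(b_k)\in\mathrm{SL}_2(\mathbb Q)^r$, define $X_b\to Y$ in two steps. First blow up $O$. Then, on the exceptional curve $\mathbb P(T_oY)=\mathbb P^1$ over each $o\in O_k$, blow up the three points of $b_k\Theta$.

Both centres are Galois-stable, so $X_b$ is a smooth projective rational surface over $\mathbb Q$. It contains a copy of $D$. Put $U_b=X_b\setminus D$.

Let $X$ be either $Y$ or some $X_b$. Each transport $T$ gives a birational $\mathbb Q$-morphism
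$$\pi_T:X\to Y\xrightarrow{\,T\,}Y_{ij}\to\mathbb P^1\times\mathbb P^1 .$$
Put $H_X=\pi_{\mathrm{id}}^*\mathcal O(1,1)$.

**Proposition 8.** *Let $L\in\operatorname{Pic}X$ be nef and Galois-invariant, with $L^2=2$ and $K_X\cdot L=-4$. Then $L=\pi_T^*\mathcal O(1,1)$ for some transport $T$.*

*Proof.* For a given $T$, let $E$ run over the total transforms of the exceptional curves of the point blow-ups making up $\pi_T$. Write
$$L=eF_x+dF_y-\sum m_EE,\qquad K_X=-2F_x-2F_y+\sum E .$$
Here $m_E=L\cdot E\ge0$. The integers $d=L\cdot F_x$ and $e=L\cdot F_y$ are positive by the Hodge index theorem. Galois-conjugate classes $E$ have equal $m_E$.

Choose $T:Y\to Y_{ij}$ so that $d+e$ is minimal. The argument below is symmetric in $x$ and $y$; in particular, it does not use that there are only two polynomials $P_i$. So we may assume $d\le e$.

*Step 1: the effect of a move.* For each index $h$, let $\mu_h$ be the common value of $m_{E_a}$ on the roots of $P_h$. Follow $T$ by the move $Y_{ij}\to Y_{i'j}$. This preserves $d$ and replaces $e$ by some $e'$. Compute the degree of $L$ on the strict transform of $y=0$ before and after the move. By Lemma 5,
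$$e-N\mu_i=e'-N(d-\mu_{i'}).$$
Minimality gives $e'\ge e$. Hence
$$\mu_i+\mu_{i'}\le d\qquad\text{for all }i'\ne i.\tag{3}$$

*Step 2: large multiplicities.* Let $\mathcal B=\{E:2m_E>d\}$.

Suppose $E$ is not of the form $E_a$ with $a\in\mathcal P$. Then $E$ has a Galois conjugate $E'$ lying over a different point of the same line $x=\text{const}$. For $E=E_a$ with $a\in\mathcal Q$, take another root of the same polynomial. For $E$ lying over $T(O)$, use Lemma 6(ii) and a Galois automorphism that fixes $\sqrt2$ and negates $\sqrt3$. The class $F_x-E-E'$ is effective, so $2m_E\le d$.

Thus $\mathcal B$ consists of curves $E_a$ with $a\in\mathcal P$. By (3), they all lie over $y=0$ or all lie over $y=\infty$. So $F_y-\sum_{\mathcal B}E$ is effective. Also $\mathcal B$ is Galois-stable. Therefore
$$\sum_{E\in\mathcal B}m_E\le e,\qquad\text{and}\qquad |\mathcal B|\ge N\ \text{ if }\mathcal B\ne\emptyset.\tag{4}$$

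*Step 3: the Noether–Fano inequality.* Put $c=2e-2d-\sum_{E\in\mathcal B}(2m_E-d)$. Then
$$dK_X+2L=cF_x+\sum_{E\notin\mathcal B}(d-2m_E)E+\sum_{E\in\mathcal B}(2m_E-d)(F_x-E).$$
Both sums are effective. Intersecting with $L$ gives
$$4-4d\ge cd .$$
If $\mathcal B\neq\emptyset$, then (4) gives $c\ge(N-2)d>0$, which contradicts $d\ge 1$. So $\mathcal B=\emptyset$ and $c=2(e-d)\ge0$. The inequality now forces $d=e=1$. Finally, $2=L^2=2-\sum m_E^2$ shows that all $m_E$ vanish. ∎

**Proposition 9.** *Let $(X,X')$ be $(Y,Y)$ or $(X_b,X_{b'})$. Let $\varphi:X\to X'$ be a $\overline{\mathbb Q}$-isomorphism such that $\varphi^*H_{X'}$ is Galois-invariant. Then $\varphi$ is the lift of an element of $G$.*

*Proof.* By Proposition 8, $\varphi^*H_{X'}=\pi_T^*\mathcal O(1,1)$ for some transport $T:Y\to Y_{ij}$. Let $\pi':X'\to\mathbb P^1\times\mathbb P^1$ be the standard morphism. The morphisms $\pi'\varphi$ and $\pi_T$ are given by the same complete linear system. So $\pi'\varphi=\tau\pi_T$ for some $\tau\in\operatorname{Aut}(\mathbb P^1\times\mathbb P^1)$.

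The map $\tau$ carries the points of $\mathbb P^1\times\mathbb P^1$ blown up by $\pi_T$ onto those blown up by $\pi'$. In both configurations, each side contains at least $N$ of these points, and every other line of the two rulings contains at most two. So $\tau$ preserves the square, and $\tau(Z_{ij})=Z_{00}$.

An automorphism preserving the square has the form $(\lambda x^{\pm1},\lambda' y^{\pm1})$ or $(\lambda y^{\pm1},\lambda' x^{\pm1})$. The sets $\mathcal P$ and $\mathcal Q$ are disjoint, so Lemma 4(ii) excludes the second form and gives $\tau=\mathrm{id}$. Hence $(i,j)=(0,0)$ and $\varphi$ lifts $T$. By Lemma 6(ii), $T\in G$. ∎

**Proof of Theorem 3.** By Lemma 7, every automorphism of $Y_{\overline{\mathbb Q}}$ satisfies the hypothesis of Proposition 9. Thus $\operatorname{Aut}(Y_{\overline{\mathbb Q}})=G$. Take $o_k=(\xi_k,\eta_k)$ and apply Lemmas 5 and 6(i). ∎

**Proposition 10.** *For $b,b'\in\mathrm{SL}_2(\mathbb Q)^r$, the following are equivalent.*

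*(i) Some $(g_k)\in M$ satisfies $g_kb_k\Theta=b'_k\Theta$ for all $k$.*

*(ii) Some element of $G$ lifts to a $\mathbb Q$-isomorphism $X_b\to X_{b'}$. Such a lift is the identity on $D$.*

*(iii) $X_b\cong X_{b'}$ over $\mathbb Q$.*

*(iv) $U_b\cong U_{b'}$ over $\overline{\mathbb Q}$.*

*Proof.* Each $g\in G$ lifts to $\operatorname{Bl}_OY$ and acts by $\rho_k(g)$ on the exceptional curves over $O_k$. It lifts to an isomorphism $X_b\to X_{b'}$ exactly when it matches the centres of the second blow-ups. So (i) and (ii) are equivalent.

Clearly (ii) implies (iii) and (iv). A $\mathbb Q$-isomorphism satisfies the hypothesis of Proposition 9, so (iii) implies (ii).

Assume (iv), and let $\varphi:X_b\dashrightarrow X_{b'}$ be the induced birational map. Suppose $\varphi$ is not a morphism. Resolve it by a minimal sequence of point blow-ups; these all lie over $D$. By minimality, the last exceptional $(-1)$-curve is not contracted in $X_{b'}$. Its image is a component of $D$, since $\varphi$ is an isomorphism $U_b\to U_{b'}$. Self-intersection does not decrease under blowing down, so this component has self-intersection at least $-1$. This contradicts $D_h^2\le -N$.

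The same argument applies to $\varphi^{-1}$. So $\varphi$ is an isomorphism with $\varphi(D)=D$.

Since $K_Y+D\sim0$, the class $K_{X_b}+D$ is represented by an effective divisor whose support is the whole exceptional locus of $X_b\to Y$. Being exceptional, this divisor is the only member of its linear system. The same holds on $X_{b'}$. So $\varphi$ matches the two exceptional loci and descends to an automorphism of $Y_{\overline{\mathbb Q}}$. That automorphism lies in $G$, which gives (ii). ∎

## 6. Encoding a recursively enumerable set

The next lemma combines standard constructions of Higman and Mihailova.

**Lemma 11.** *Let $\Sigma\subset\mathbb Z$ be recursively enumerable. There are a torsion-free group $\Gamma\subset\mathrm{SL}_2(\mathbb Z)$, a finitely generated subgroup $M\subset\Gamma\times\Gamma$ and an element $b(t)\in\mathrm{SL}_2(\mathbb Z[t])^2$ with the following property. For all $n\in\mathbb Z$ we have $b(n)\in\Gamma\times\Gamma$, and $b(n)\in M$ if and only if $n\in\Sigma$.*

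*Proof.* Consider the recursively presented group
$$\Pi_0=\langle z_1,z_2,z_3,z_4\mid z_1^nz_2z_1^{-n}=z_3^nz_4z_3^{-n}\ \ (n\in\Sigma)\rangle .$$
In the free group on $z_1,z_2$, the elements $z_1^nz_2z_1^{-n}$, $n\in\mathbb Z$, form a free basis of a subgroup. The same holds for $z_3,z_4$. So $\Pi_0$ is an amalgamated product of two free groups. The two factors meet only in the amalgamated subgroup. Hence the displayed equation holds in $\Pi_0$ exactly for $n\in\Sigma$.

By Higman's theorem [Hi], every finitely generated recursively presented group embeds in a finitely presented group. Embed $\Pi_0$ in such a group $\Pi$. Choose a finite presentation of $\Pi$ on generators $z_1,\dots,z_s$ that include the four above.

Let $\Gamma$ be the free group on $z_1,\dots,z_s$. Following [Mi], let $M\subset\Gamma\times\Gamma$ consist of the pairs whose two entries have the same image in $\Pi$. It is generated by the pairs $(z_i,z_i)$ and $(w,1)$, where $w$ runs over the finitely many relators.

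The matrices $e_+(2)$ and $e_-(2)$ freely generate a free group (Sanov). So $z_i\mapsto e_-(2i)e_+(2)e_-(-2i)$ embeds $\Gamma$ in $\mathrm{SL}_2(\mathbb Z)$. Each $z_i$ becomes unipotent. Therefore $z_i^t:=1+t(z_i-1)$ lies in $\mathrm{SL}_2(\mathbb Z[t])$ and specializes to $z_i^n$ at $t=n$. Take
$$b(t)=(z_1^tz_2z_1^{-t},\ z_3^tz_4z_3^{-t}).\qquad∎$$

## 7. Proof of Theorem 1

Apply §§2–5 with $r=2$ to the group $M$ of Lemma 11.

An element of $\Gamma$ that preserves $\Theta$ has sixth power $\pm1$, so it is trivial. Hence for $b,b'\in\Gamma\times\Gamma$, condition (i) of Proposition 10 says that $b'\in Mb$. Since $0\in\Sigma$, we have $b(0)\in M$. Therefore
$$\text{the conditions of Proposition 10 hold for }\big(b(0),b(n)\big)\iff n\in\Sigma.\tag{5}$$

### Smooth surfaces: parts (a) and (b1)

The points $b_k(t)\Theta$ on the exceptional curves over $O_k$, for $k=1,2$, form a closed subscheme of $(\operatorname{Bl}_OY)\times\mathbb A^1$. It is defined over $\mathbb Q$ and is finite étale over $\mathbb A^1$. Let $\mathcal X$ be the blow-up along this subscheme, and put $\mathcal U=\mathcal X\setminus(D\times\mathbb A^1)$.

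Then $\mathcal X\to\mathbb A^1$ is smooth and projective, with $\mathcal X_n=X_{b(n)}$ and $\mathcal U_n=U_{b(n)}$. Parts (a) and (b1) follow from (5).

### Smooth projective threefolds: part (b2)

Fix an elliptic curve $C$ over $\mathbb Q$ with two distinct rational points $p_1,p_2$. Let $V_b$ be the blow-up of $X_b\times C$ along
$$\big((D_1\cup D_3)\times\{p_1\}\big)\ \cup\ \big((D_2\cup D_4)\times\{p_2\}\big).$$
This centre is a disjoint union of four smooth rational curves. The same blow-up of $\mathcal X\times C$ is a smooth projective family with fibres $V_{b(n)}$. If $n\in\Sigma$, then Proposition 10(ii) gives $V_{b(0)}\cong V_{b(n)}$ over $\mathbb Q$.

Conversely, let $\Phi:V_b\to V_{b'}$ be a $\overline{\mathbb Q}$-isomorphism. The fibres over $C$ are connected unions of rational surfaces, so every morphism from a fibre to $C$ is constant. Thus $\Phi$ covers an automorphism $\gamma$ of $C$. It preserves $\{p_1,p_2\}$, because these are the points with reducible fibres.

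Over $C^\circ=C\setminus\{p_1,p_2\}$, the map $\Phi$ is an algebraic family of isomorphisms $\varphi_p:X_b\to X_{b'}$. Since $C^\circ$ is connected, they all induce the same map on Picard groups.

An automorphism of $X_b$ that acts trivially on the Picard group preserves every exceptional curve. It descends to an automorphism of $\mathbb P^1\times\mathbb P^1$ that preserves each ruling and fixes $Z_{00}$ pointwise, so it is the identity. Hence $\varphi_p=\varphi$ is independent of $p$, and $\Phi$ is a lift of $\varphi\times\gamma$.

The centre of each blow-up is the locus over which its fibres have positive dimension. So $\varphi\times\gamma$ maps centre onto centre. Thus $\varphi(D)=D$ and $U_b\cong U_{b'}$. Now (5) proves (b2).

### Normal projective surfaces: part (b3)

We first show that $D\subset Y$ can be contracted projectively. Take an ample divisor $H_0$ on $Y$ defined over $\mathbb Q$. By negative definiteness, there is a divisor $\Delta=\sum r_hD_h$ with positive rational coefficients such that $L=H_0+\Delta$ is orthogonal to every $D_h$. The class $L$ is Galois-invariant. After multiplying by a suitable integer and using Lemma 7, we may assume that:

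- $\Delta$ is integral and $H_0$ is very ample;
- $H^1(Y,\mathcal O(H_0))=0$;
- $L|_D$ is trivial.

For $h\ge1$, the kernel of $\operatorname{Pic}((h+1)D)\to\operatorname{Pic}(hD)$ is a quotient of $H^1(D,\mathcal O_D(-hD))$. Since $\omega_D$ is trivial, this group is dual to $H^0(D,\mathcal O_D(hD))$. The latter vanishes because $D$ has negative degree on each of its components. So $L$ is trivial on every $hD$, and hence on $\Delta$.

The exact sequence
$$0\to\mathcal O(H_0)\to\mathcal O(L)\to\mathcal O_\Delta\to0$$
now gives a section of $L$ with no zero on $D$. The sections coming from $H_0$ vanish on $D$ and embed $Y\setminus D$. So $|L|$ is base point free and contracts exactly $D$.

Its Stein factorization $Y\to\widehat Y$ is defined over $\mathbb Q$. The surface $\widehat Y$ is normal and projective, and the map is an isomorphism away from $D$. The image of $D$ is a singular point, since $D$ contains no $(-1)$-curve.

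Repeat the construction of $\mathcal X$ with $\widehat Y$ in place of $Y$. The fibre $\widehat X_{b(n)}$ is the contraction of $D$ in $X_{b(n)}$, and its smooth locus is $U_{b(n)}$. The isomorphisms of Proposition 10(ii) descend to these contractions. Conversely, any isomorphism of the contractions preserves their smooth loci. So (5) proves (b3).

### Affine varieties and rings: parts (b4) and (c)

*Integral models.* Choose $q\ge1$ such that the following data extend over $\mathbb Z[1/q]$:

- $Y$, as a smooth projective scheme, with $D$ a relative effective Cartier divisor;
- $O$, as a finite étale closed subscheme disjoint from $D$, with the tangent basis $x\partial_x,y\partial_y$ along it;
- the finitely many automorphisms $h_j^{\pm1}$, preserving $D$ and fixing $O$.

Then all of $G$ acts over $\mathbb Z[1/q]$, with the same integer matrices $\rho_k$ along $O_k$.

The three sections of $\Theta$ are disjoint in $\mathbb P^1_{\mathbb Z}$, and $b(t)\in\mathrm{SL}_2(\mathbb Z[t])^2$. So the construction of $\mathcal X$ and $\mathcal U$ works over $\mathbb Z[1/q][t]$. We keep the same names for these models. For every $n\in\Sigma$ we have $\mathcal U_n\cong\mathcal U_0$ over $\mathbb Z[1/q]$.

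Fix a closed embedding $\mathcal X\subset\mathbb P^s\times\mathbb A^1$ over $\mathbb Z[1/q][t]$. The resulting morphism $\mathcal U\to\mathbb P^s$ is affine, because $\mathcal U$ is the complement of an effective Cartier divisor in $\mathcal X$.

*An affine torsor.* Let $J$ be the affine scheme of idempotent $(s+1)\times(s+1)$ matrices of rank one. Sending a matrix to its image makes $J$ a torsor over $\mathbb P^s$ under $\Omega^1_{\mathbb P^s}$ [Jo].

Put $\mathcal N=\mathcal O^{s+1}/\mathcal O(-1)$. Let $J'$ be the total space of the pullback of $\mathcal O\oplus\mathcal N^{s+1}$ to $J$. Then $J'$ is affine. It is a torsor over $\mathbb P^s$ under the vector bundle
$$\mathcal E=\Omega^1\oplus\mathcal O\oplus\mathcal N^{s+1},\qquad \ell:=\operatorname{rank}\mathcal E=(s+1)^2 .$$
After pullback to any affine scheme, the Euler sequences split. This gives $\Omega^1\oplus\mathcal O\cong\mathcal O(-1)^{s+1}$ and $\mathcal O(-1)\oplus\mathcal N\cong\mathcal O^{s+1}$. So the pullback of $\mathcal E$ to any affine scheme is free.

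Put $\mathcal W=\mathcal U\times_{\mathbb P^s}J'$. This scheme is affine and of finite type over $\mathbb Z[t]$. Define $\mathcal A$ by
$$\operatorname{Spec}\mathcal A=\mathcal W\times\mathbb A^\ell .$$
Over $\mathbb Q$, the fibre at $t=n$ is a smooth affine variety. It is a Zariski locally trivial $\mathbb A^{2\ell}$-bundle over $U_{b(n)}$.

*Suppose $n\in\Sigma$.* Identify $\mathcal U_n$ with $\mathcal U_0$ over $\mathbb Z[1/q]$. The fibre product $\mathcal W_n\times_{\mathcal U_0}\mathcal W_0$ is a torsor under a pullback of $\mathcal E$ over each of the affine schemes $\mathcal W_n$ and $\mathcal W_0$. Both pullbacks are free, and torsors under vector bundles on affine schemes are trivial. Therefore
$$\mathcal W_n\times\mathbb A^\ell\;\cong\;\mathcal W_n\times_{\mathcal U_0}\mathcal W_0\;\cong\;\mathcal W_0\times\mathbb A^\ell .$$
That is, $\mathcal A/(t-n)\cong\mathcal A/(t)$.

*The converse.* Let $p:W\to U_b$ and $p':W'\to U_{b'}$ be Zariski locally trivial $\mathbb A^{2\ell}$-bundles over $\overline{\mathbb Q}$, and let $\Phi:W\to W'$ be an isomorphism. We show that $U_b\cong U_{b'}$, following [IF].

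A regular form on a smooth variety is *logarithmic* if it has logarithmic poles on a normal crossings compactification. This does not depend on the compactification, and it is preserved by pullback under morphisms [Ii, Ch. 11]. The form $\omega=dx\wedge dy/(xy)$ is a nonzero logarithmic $2$-form on $U_{b'}$.

Let $U^\circ\subset U_b$ be any nonempty open set over which $p$ is trivial. Consider the dominant morphism
$$\psi=p'\Phi:U^\circ\times\mathbb A^{2\ell}\to U_{b'}.$$
The line $\mathbb A^1$ has no nonzero logarithmic $1$-form. So by the Künneth formula, the logarithmic form $\psi^*\omega$ is pulled back from $U^\circ$.

At a general point, $d\psi$ is surjective and $\omega$ is nondegenerate at the image. There the kernel of $\psi^*\omega$ equals $\ker d\psi$. Hence $d\psi$ kills the $\mathbb A^{2\ell}$ directions, and $\psi$ factors through $U^\circ$.

These factorizations glue to a morphism $U_b\to U_{b'}$. The same argument for $\Phi^{-1}$ gives its inverse.

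By (5), the family $\operatorname{Spec}(\mathcal A\otimes\mathbb Q)\to\mathbb A^1_{\mathbb Q}$ satisfies (b4). A ring isomorphism $\mathcal A/(t-n)\cong\mathcal A/(t)$ remains an isomorphism after tensoring with $\overline{\mathbb Q}$, so it forces $n\in\Sigma$. This proves (c) and completes the proof of Theorem 1. ∎
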